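\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\bL{\mathbb{L}}
\def\bH{\mathbb{H}}
\def\bR{{\mathbf R}}
\def\Ga{\mathbb{G}_a}
\def\Gm{\mathbb{G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\mb}{\mathfrak{b}}
\newcommand{\mt}{\mathfrak{t}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\pgl}{\mathfrak{pgl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
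\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\wt}{\operatorname{wt}}

\title[Hodge cohomology of classifying stacks]
{Hodge cohomology of classifying stacks over integers and simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC: 14D23, 14F40, 14J17, 20G10.}

\begin{document}

\begin{abstract}
We study the Hodge cohomology of the classifying stack $BG$ at the torsion primes of a split semisimple group $G.$ Equivalently, we study the cohomology of $G$ with coefficients in polynomial functions on its Lie algebra.

Let $G$ be $PGL_n$ or a simply connected group of type $E_6,$ $E_7$ or $E_8.$ We prove that over any commutative ring this cohomology ring is the coherent cohomology of a stack of deformations of the corresponding simple singularity. This stack is the quotient of an affine space by an explicit unipotent group. For $E_8$ these have dimensions $15$ and $7.$

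As an application, we find all the integral Hodge cohomology groups of $BE_6,$ and of $BPGL_n$ for squarefree $n.$ We do the same for $BE_7$ over $\Z[1/2]$ and for $BE_8$ over $\Z[1/6].$
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the Hodge cohomology of classifying stacks of semisimple groups, with emphasis on its torsion.

Let $G$ be a split semisimple group over $\Z,$ with Lie algebra $\mg$ and Weyl group $W.$ For a commutative ring $K$ we put
$$H^{s,j}(G,K):=H^s(G_K,\Sym^j(\mg_K^*)).$$
We call $j$ the {\it weight}. By a theorem of Totaro \cite{Tot}, these groups are the Hodge cohomology groups of the classifying stack:
$$H^{s,j}(G,K)\cong H^{s+j}(BG_K,\Omega^j).$$
The part with $s=0$ is the ring of invariants $K[\mg]^G.$ Away from finitely many primes, nothing else is present.

\begin{theo}\label{th:totaro}(\cite{Tot}) Let $K$ be a field whose characteristic is not a torsion prime of $G.$ Then $H^{s,j}(G,K)=0$ for $s>0,$ and $K[\mg]^G$ is a polynomial ring on generators whose weights are the fundamental degrees of $W.$\end{theo}

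The torsion primes of $PGL_n$ are the prime divisors of $n.$ They are $2,3$ for the simply connected groups $E_6$ and $E_7,$ and $2,3,5$ for $E_8.$ The paper \cite{Tot} opened the problem of computing the Hodge cohomology at such primes. The previous complete computations that we know of are in characteristic $2.$ Totaro \cite{Tot} treated the orthogonal groups, Primozic \cite{Pr} treated $G_2$ and spin groups of small rank, and Kubrak and Scavia \cite{KS} treated $PGL_{4m+2}$ and $PSO_{4m+2}.$

Over the complex numbers, the quotient $\mg/\!/G$ for a simply laced group is the base of the semiuniversal deformation of the simple singularity of the same type \cite{Br}. To write this deformation in its usual normal form, one removes some coefficients by changes of variables, and this requires division by small primes. We show that if one keeps these coefficients, and divides by the changes of variables in the sense of stacks, then one recovers the whole Hodge cohomology over $\Z.$

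For $PGL_n,$ let $V$ be the affine space of monic polynomials of degree $n$ in one variable, and let $U=\Ga$ act on it by translations of the variable. For $E_8,$ let $V$ be the affine space of polynomials
$$y^2-x^3+z^5+\sum a_{ijl}\,x^iy^jz^l,\qquad 2i+3j+l\leq 5,\quad (i,j,l)\ne(0,0,5),$$
and let $U$ be the group of substitutions
$$z\mapsto z+u_6,\quad x\mapsto x+u_4z+u_{10},\quad y\mapsto y+u_5x+u_3z^2+u_9z+u_{15}.$$
The coefficient $a_{ijl}$ has weight $30-10i-15j-6l,$ and $u_i$ has weight $i.$ The analogous pairs $(V,U)$ for $E_6$ and $E_7$ are defined in Subsection \ref{ssec:equations}. Throughout the paper $E_6,$ $E_7,$ $E_8$ denote the split simply connected groups.

The first main result is a comparison theorem (see Theorem \ref{th:comparison}).

\begin{theo}\label{th:comparison_intro}Let $G$ be one of $PGL_n,$ $E_6,$ $E_7,$ $E_8.$ For any commutative ring $K$ there is an isomorphism of bigraded rings
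$$H^{\bullet}(G_K,K[\mg])\cong H^{\bullet}(U_K,K[V]).$$
In particular, $K[\mg]^G\cong K[V]^U.$\end{theo}

At many torsion primes the right hand side can be computed in closed form. For a prime $p$ we put
\begin{equation}\label{nu}\nu_{2r}=pr,\qquad \nu_{2r+1}=pr+1.\end{equation}
The second main result is this computation (see Theorem \ref{th:torsion}).

\begin{theo}\label{th:torsion_intro}Let $(G,p)$ be one of the pairs in the table below, where $p\nmid m.$ For each $s>0,$ the group $H^{s,\bullet}(G,\Z_{(p)})$ is a free graded module over a polynomial algebra over $\F_p.$ The weights of the variables and of the basis elements are as follows.
$$\begin{array}{c|c|c}
(G,p) & \text{variables} & \text{basis}\\ \hline
(PGL_{pm},p) & p(p-1)\ \text{ and }\ ip^2,\ 2\leq i\leq m & \nu_s\\
(E_6,2) & 4,\ 6,\ 16,\ 24 & 3s,\ 3s+2\\
(E_6,3) & 18,\ 24,\ 27 & 4\nu_s,\ 4\nu_{s+1}-2,\ 4\nu_{s+1}+1,\ 4\nu_{s+2}-1\\
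(E_7,3) & 18,\ 24,\ 54 & 4\nu_s,\ 4\nu_{s+1}-2\\
(E_8,5) & 100,\ 120 & 6\nu_s,\ 6\nu_{s+1}-4
\end{array}$$\end{theo}

This determines all the groups $H^{s,j}(G,\Z)$ for $G=E_6$ and for $G=PGL_n$ with $n$ squarefree. It also determines them for $E_7$ after inverting $2,$ and for $E_8$ after inverting $6.$ The dimensions over fields follow, including the Hilbert series of the rings of invariants (Corollary \ref{cor:fields}). The first row of the table with $p=2$ corresponds to the case treated in \cite{KS}.

We do not obtain a closed formula for $(PGL_n,p)$ with $p^2\mid n,$ nor for $(E_7,2),$ $(E_8,2)$ and $(E_8,3).$ In these cases our description is the one given by Theorem \ref{th:comparison_intro}.

Let us describe the contents of the sections, together with the sources of the methods.

Section \ref{sec:Hodge} expresses the Hodge cohomology of $BG$ through a cosimplicial ring $\Gamma^{\bullet},$ which depends only on the action of $W$ on the weight lattice. The ring $\Gamma^1$ is a form of the equivariant cohomology of the flag variety, as studied by Kostant and Kumar \cite{KK}. The localization argument in Subsection \ref{ssec:descent} goes back to Carrell and Lieberman \cite{CL}. The useful point is that $\Gamma^{\bullet}$ can be recognized from characteristic zero and from the generic point in each characteristic $p$ (Lemma \ref{lem:recognition}).

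In Section \ref{sec:singularities} we construct, for groups of type $E,$ a finite flat covering of the stack $[V/U]$ by the Cartan subalgebra. It is obtained by blowing up points on a cuspidal cubic. Over the complex numbers this construction of simultaneous resolution is classical, see Tyurina \cite{Ty} and Pinkham \cite{Pi}. The closest earlier work is that of Shepherd-Barron \cite{SB}. He constructed Weyl group coverings of deformation spaces in all characteristics, and used them to describe the integral cohomology of flag varieties.

Section \ref{sec:translations} contains the computation of the cohomology of $\Ga$ acting by translations on tuples of polynomials. The case of a single monic polynomial of degree $p$ appears in homotopy theory, in the work of Gorbounov and Mahowald \cite{GM} and Hill \cite{Hi}.

In Section \ref{sec:main} we prove the two main theorems. For $PGL_n$ the action of $\Ga$ is the algebraic form of the coaction used by Toda \cite{Tod} in topology. Kubrak and Scavia \cite{KS} used the same coaction in a spectral sequence converging to Hodge cohomology.

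\section{Hodge cohomology and the Weyl group}
\label{sec:Hodge}

\subsection{Hodge cohomology of quotient stacks}
\label{ssec:Hodge}

For a smooth algebraic stack $\cX$ over a commutative ring $K,$ with cotangent complex $\bL_{\cX},$ we put
$$\bH(\cX):=\bigoplus_{j\geq 0}\bR\Gamma(\cX,\Lambda^j\bL_{\cX}[j]).$$
The $j$-th summand is said to have weight $j.$ We use the following standard facts, see \cite[Section 2]{Tot} and \cite[Section 1]{KP}.

1) The algebra $\bH(\cX)$ is contravariant in $\cX$ and satisfies descent for smooth surjections. For the quotient stacks of finite type considered below, it commutes with derived extension of scalars.

2) Let a smooth affine group $H$ with Lie algebra $\mathfrak h$ act on a smooth scheme $Y.$ Then $\Lambda^j\bL_{[Y/H]}[j]$ is represented by the equivariant complex
\begin{equation}\label{Cartan}\Omega^j_Y\to\Omega^{j-1}_Y\otimes\mathfrak h^*\to\dots\to\cO_Y\otimes\Sym^j(\mathfrak h^*).\end{equation}
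Here the last term is in degree zero, and the differential is the contraction with the vector fields of the action.

In particular, the cohomology ring of $\bH(BH)$ is $H^{\bullet}(H,K[\mathfrak h]).$

\subsection{A cosimplicial ring}
\label{ssec:cosimplicial}

In the rest of this section $G$ is one of $E_6,E_7,E_8$ over $\Z.$ Choose a split maximal torus and a Borel subgroup $T\subset B\subset G,$ with Lie algebras $\mt\subset\mb.$ We regard $\mt$ as an affine space and put $A:=\Z[\mt].$ This is the symmetric algebra of the weight lattice, graded by weight. For a prime $p$ we denote by $k_p$ the field of fractions of $A/p.$ Every root has pairing $-1$ with some coroot, so every root is nonzero in $k_p.$

Let $\cC^n$ be the ring of $W$-equivariant maps $W^{n+1}\to A.$ These rings form a cosimplicial ring. The vertices give homomorphisms
$$v_i:A\to\cC^n,\qquad v_i(a)(w_0,\dots,w_n)=w_i(a),\qquad 0\leq i\leq n.$$
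We consider $\cC^n$ as an $A$-module by means of $v_0.$ Restriction to $w_0=1$ identifies it with the free module $\Map(W^n,A).$

\begin{defi}The subring $\Gamma^n\subset\cC^n$ consists of the elements which have a nonzero integer multiple in the subring generated by $v_0(A),\dots,v_n(A).$\end{defi}

These subrings form a cosimplicial graded subring $\Gamma^{\bullet}\subset\cC^{\bullet}.$

\begin{lemma}\label{lem:recognition}Let $\varphi:D^{\bullet}\to\cC^{\bullet}$ be a homomorphism of cosimplicial graded commutative rings, which is the identity of $A$ in cosimplicial degree zero. Suppose that for each $n$ the following conditions hold:

(i) $D^n$ is a free $A$-module of rank $|W|^n$ via $v_0;$

(ii) the $\Q$-algebra $D^n\otimes\Q$ is generated by $v_0(A),\dots,v_n(A);$

(iii) for each prime $p,$ the map $D^n\otimes_Ak_p\to\Map(W^n,k_p)$ is surjective.

Then $\varphi$ is an isomorphism of $D^{\bullet}$ onto $\Gamma^{\bullet}.$\end{lemma}

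\begin{proof}The map $\varphi^n$ is a map of free $A$-modules of equal rank. By (iii) its determinant is nonzero modulo each prime. Hence $\varphi^n$ is injective and remains injective modulo each prime, so its cokernel has no $\Z$-torsion. The image contains the subring generated by the $v_i(A),$ and therefore it contains $\Gamma^n.$ The opposite inclusion follows from (ii).\end{proof}

\subsection{Descent from the Borel subgroup}
\label{ssec:descent}

\begin{prop}\label{prop:group_side}For any commutative ring $K$ there is an isomorphism of bigraded rings
$$H^{\bullet}(G_K,K[\mg])\cong H^{\bullet}(\Gamma^{\bullet}\otimes K).$$\end{prop}

\begin{proof}The \v Cech nerve of the smooth surjection $BB\to BG$ has terms
$$\cX_n=[(G/B)^{n+1}/G]=[Y_n/B],\qquad Y_n=(G/B)^n.$$

We first note that
\begin{equation}\label{BB}\bR\Gamma(B,\Z[\mb])=A.\end{equation}
Indeed, let $N\subset B$ be the unipotent radical, and call its roots positive. The left hand side is computed by the $T$-invariants in the cobar complex of $N$ with coefficients in $\Z[\mb].$ All characters of $T$ occurring in $\Z[N]$ and in $\Z[\mb]$ are sums of negative roots, and the invariant parts are $\Z$ and $A$ respectively. This gives \eqref{BB}.

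Over any field the groups $H^b(G/B,\Omega^c)$ vanish for $b\ne c,$ and the groups $H^c(G/B,\Omega^c)$ are trivial $G$-modules of total dimension $|W|$ \cite[II.6.18]{J}. By base change and the K\"unneth formula, over $\Z$ the groups $H^b(Y_n,\Omega^c)$ vanish for $b\neq c,$ and for $b=c$ they are free, of total rank $|W|^n,$ with trivial action of $B.$

Now filter the complexes \eqref{Cartan} by the degree of forms, and apply \eqref{BB}. We see that $\bH(\cX_n)$ is concentrated in cohomological degree zero. Moreover, the ring $D^n:=H^0(\bH(\cX_n))$ has a finite filtration by $A$-submodules with subquotients $H^c(Y_n,\Omega^c)\otimes A.$ The same computation applies to $[Y_n/T],$ and it shows that the restriction map
\begin{equation}\label{B_to_T}\bH([Y_n/B])\to\bH([Y_n/T])\end{equation}
is an isomorphism.

Since $D^n$ is free over $\Z,$ we have $\bH(\cX_{n,K})=D^n\otimes K.$ So the descent spectral sequence has a single row, and it gives an isomorphism of rings
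$$H^{\bullet}(G_K,K[\mg])\cong H^{\bullet}(D^{\bullet}\otimes K).$$

Each $T$-fixed point $(w_0B,\dots,w_nB)$ defines a morphism $BT\to\cX_n.$ The restrictions along these morphisms form a cosimplicial homomorphism $\varphi:D^{\bullet}\to\cC^{\bullet}.$ It remains to check the conditions of Lemma \ref{lem:recognition}.

Condition (i) has been proved above. Further, we have
$$D^n\otimes_A\Q=\bigoplus_cH^c(Y_{n,\Q},\Omega^c),$$
where $A\to\Q$ is the augmentation. By Borel's theorem this algebra is generated by the Chern classes of the homogeneous line bundles on the $n$ factors. These classes are images of elements of $v_1(A),\dots,v_n(A).$ Hence (ii) follows from the graded Nakayama lemma.

To check (iii), we use \eqref{B_to_T}. The sum over $j$ of the complexes \eqref{Cartan} for $T$ is the Koszul complex $\cK$ of the tautological vector field on $Y_n\times\mt.$ By the filtration above, $T$ acts trivially on its hypercohomology. Thus $D^n=\bR\Gamma(Y_n\times\mt,\cK).$ It follows that $D^n\otimes_Ak_p$ is the hypercohomology of the Koszul complex of the vector field on $Y_{n,k_p}$ defined by the generic element $\xi\in\mt(k_p).$

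No root vanishes on $\xi,$ so each $T$-fixed point is an isolated reduced zero of this vector field. The zero scheme is proper and $T$-stable, hence each of its connected components contains a fixed point. Therefore the zero scheme is the reduced set $W^n$ of fixed points, and the Koszul complex is a resolution of its structure sheaf. We conclude that the restriction map $D^n\otimes_Ak_p\to\Map(W^n,k_p)$ is an isomorphism.\end{proof}

\section{Simple singularities and del Pezzo surfaces}
\label{sec:singularities}

In this section $G=E_r$ with $r\in\{6,7,8\},$ and $d=9-r.$

\subsection{Equations and substitutions}
\label{ssec:equations}

We give the ring $\Z[x,y,z]$ two gradings, called degree and weight, and we fix a polynomial $f$ which is homogeneous of degree $e$ and of weight $h.$
$$\begin{array}{c|c|c|c|c|c}
 & \deg(x,y,z) & \wt(x,y,z) & f & e & h\\ \hline
E_6 & (1,1,1) & (4,3,6) & y^2z-x^3 & 3 & 12\\
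E_7 & (1,2,1) & (4,9,6) & y^2-x^3z & 4 & 18\\
E_8 & (2,3,1) & (10,15,6) & y^2-x^3 & 6 & 30
\end{array}$$
The polynomial $F_0:=f+z^{e-1}$ is homogeneous of weight $h.$ In characteristic zero it defines the simple singularity of type $E_r.$

\begin{defi}1) We denote by $V$ the affine space over $\Z$ of polynomials
$$F=F_0+\sum_{\mu}a_{\mu}\mu,$$
where $\mu$ runs over the monomials of degree less than $e,$ other than $z^{e-1}.$

2) We denote by $U$ the group scheme of substitutions which add to each variable $v\in\{x,y,z\}$ a polynomial of degree less than $\deg v.$\end{defi}

The partial derivatives of $f$ lie in the ideal $(x,y).$ Hence a substitution from $U$ does not change the coefficient of $z^{e-1},$ and $U$ acts on $V.$

We give $a_{\mu}$ the weight $h-\wt\mu.$ The coefficient of a monomial $\mu$ in the polynomial added to $v$ is given the weight $\wt v-\wt\mu.$ Then the group law and the action are homogeneous. Listing the monomials, we obtain the following weights of coordinates.
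\begin{equation}\label{weights}\begin{array}{c|l|l}
 & U & V\\ \hline
E_6 & 3,4,6 & 3,4,6;\ \ 2,5,6,8,9,12\\
E_7 & 3,4,5,6,9 & 3,4,5,6,9;\ \ 2,6,8,10,12,14,18\\
E_8 & 3,4,5,6,9,10,15 & 3,4,5,6,9,10,15;\ \ 2,8,12,14,18,20,24,30
\end{array}\end{equation}
All weights are positive. The weights of $V$ are those of $U$ together with the fundamental degrees of $W,$ and the product of the latter is $|W|.$

\subsection{Blowing up points on a cuspidal cubic}
\label{ssec:blowups}

Let $I=\Z e_0\oplus\dots\oplus\Z e_r$ be the lattice with the diagonal form $(1,-1,\dots,-1),$ and put $\kappa=3e_0-e_1-\dots-e_r.$ Then $\kappa^{\perp}$ is the root lattice of $E_r,$ and $I/\Z\kappa$ is the weight lattice. So the points of $\mt$ are the homomorphisms $\tau:I\to\Ga$ with $\tau(\kappa)=0.$

We need the following facts from \cite{De}, which hold over an algebraically closed field of any characteristic. Let $S$ be obtained from $\PP^2$ by $r$ successive blow-ups of points, so that $\Pic S=I$ and $-K_S=\kappa.$

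1) The group of isometries of $I$ fixing $\kappa$ is $W.$

2) If $-K_S$ is nef, then $S$ is the minimal resolution of its anticanonical model, and the contracted curves are the $(-2)$-curves.

3) If in addition there are no $(-2)$-curves, then for each $w\in W$ the basis $w(e_0),\dots,w(e_r)$ comes from another presentation of $S$ as a blow-up of $r$ distinct points of a plane.

Let $C$ be the projective cuspidal cubic $y^2=x^3$ over $\Z,$ and let $o$ be its point at infinity. The smooth locus of $C$ is $\Ga$ with the coordinate $u=x/y.$ It is identified with $\Pic^0C$ by $q\mapsto\cO_C(q-o).$ The module $H^0(C,\cO_C(N\cdot o))$ has the basis $u^{-i},$ where $0\leq i\leq N$ and $i\ne 1.$ It follows that
\begin{equation}\label{ring_of_C}\bigoplus_{n\geq 0}H^0(C,\cO_C(nd\cdot o))=\Z[x,y,z]/(f),\end{equation}
where now $x,y,z$ stand for the functions $u^{-2},u^{-3},1,$ placed in the degrees given in Subsection \ref{ssec:equations}.

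We construct a smooth projective family of surfaces $S\to\mt.$ For a point $\tau$ of $\mt,$ put $q_i=\tau(e_i)$ and regard it as a smooth point of $C.$ Embed $C$ in a projective plane by the line bundle $\cO_C(2o+q_0),$ and blow up successively the points $q_1,\dots,q_r$ of the strict transforms of $C.$ The last strict transform is again $C.$ It is an anticanonical divisor on the resulting surface $S_{\tau}.$ The restriction to $C$ of a class $l\in I$ is $\cO_C((l\cdot\kappa)o),$ twisted by $\tau(l)\in\Pic^0C.$ In particular, we can fix an isomorphism
$$\cO_S(C)|_{C\times\mt}\cong\cO_{C\times\mt}(d\cdot o).$$
The curve $C$ is irreducible and $C^2=d>0,$ so $-K_{S_{\tau}}$ is nef for each geometric point $\tau.$ The whole construction is equivariant for the action of $\Gm$ in which $u$ and the linear functions on $\mt$ have weight $1.$

Consider the $A$-algebra
$$R:=\bigoplus_{n\geq 0}H^0(S,\cO_S(nC)),$$
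and let $\zeta\in R_1$ be the tautological section. It has weight zero. For a polynomial $F$ of degree $e,$ we denote by $\widetilde F$ its homogenization with respect to $\zeta.$

\begin{lemma}\label{lem:equation}There is a $\Gm$-equivariant morphism $\mt\to V,$ $\tau\mapsto F_{\tau},$ and an isomorphism
$$R\cong A[x,y,z,\zeta]/(\widetilde{F_{\tau}}),$$
which reduces to \eqref{ring_of_C} modulo $\zeta.$ The formation of $R$ commutes with base change.\end{lemma}

\begin{proof}On each geometric fiber we have the exact sequences
$$0\to\cO((n-1)C)\to\cO(nC)\to\cO_C(nd\cdot o)\to 0.$$
By induction on $n,$ they show that $\cO(nC)$ has no higher cohomology for $n\geq 0.$ Hence $R$ commutes with base change, and $R/(\zeta)=A[x,y,z]/(f).$

Lift $x,y,z$ to elements of $R$ which are homogeneous for both gradings. Since $\zeta$ is not a zero divisor, $R$ is generated by $x,y,z,\zeta$ with a single relation $f+\zeta f_1,$ which we can take homogeneous for both gradings. Let $c\in A$ be the coefficient of $z^{e-1}$ in $f_1.$

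We claim that $c$ is a unit. Take a geometric fiber $S_{\tau},$ and let $\mm$ be the maximal ideal of its local ring at the cusp of $C.$ The section $z$ does not vanish at the cusp, and we use it to trivialize $\cO(C).$ Then $\zeta\in\mm^2,$ because $C$ is singular. The functions $x,y$ generate $\mm/(\zeta),$ so they are local coordinates on $S_{\tau}.$ Thus $f\notin\mm^3,$ and the relation shows that $f_1\notin\mm.$ This means that $c(\tau)\ne 0.$

So $c=\pm1,$ and after a change of the sign of $\zeta$ we have $c=1.$ We define $F_{\tau}$ by setting $\zeta=1$ in the relation. Let $b$ be the weight of $z$ in $R.$ Then $x$ and $y$ have weights $b\deg x-2$ and $b\deg y-3,$ and $f$ has weight $be-6.$ This is also the weight $b(e-1)$ of $\zeta z^{e-1}.$ Hence $b=6,$ and the weights agree with those of Subsection \ref{ssec:equations}. This gives the equivariance.\end{proof}

\begin{lemma}\label{lem:invariance}Let $\tau$ be a geometric generic point of $\mt_{\Q},$ and let $w\in W.$ Then $F_{\tau}$ and $F_{\tau\circ w}$ lie in the same $U$-orbit.\end{lemma}

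\begin{proof}A $(-2)$-curve on $S_{\tau}$ would be disjoint from $C,$ so its class would be a root on which $\tau$ vanishes. Hence there are no such curves. By fact 3), the basis $w(e_i)$ defines another contraction of $S_{\tau}$ to a plane. Each exceptional curve has intersection number $1$ with $C,$ so $C$ is mapped isomorphically onto a plane cubic. Comparing the restrictions of the classes $w(e_i)$ to $C,$ we get an isomorphism $S_{\tau}\cong S_{\tau\circ w}$ which is the identity on $C.$

The induced isomorphism $R_{\tau\circ w}\cong R_{\tau}$ preserves the ideal $(\zeta).$ On the ring \eqref{ring_of_C} it multiplies the elements of degree $n$ by the $n$-th power of a constant. After rescaling, it is the identity on this ring. Then it is given by $\zeta\mapsto\lambda\zeta$ and by the homogenization of a substitution from $U.$ It takes $\widetilde{F_{\tau\circ w}}$ to a scalar multiple of $\widetilde{F_{\tau}}.$ Reduction modulo $\zeta$ shows that this scalar is $1.$ Comparing the coefficients of $\zeta z^{e-1},$ we then find that $\lambda=1.$\end{proof}

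\subsection{The covering by the Cartan subalgebra}
\label{ssec:covering}

Put $\cD:=[V/U].$ Lemma \ref{lem:equation} gives a morphism $\pi:\mt\to\cD.$

\begin{prop}\label{prop:finite_flat}The morphism $\pi$ is finite and flat of degree $|W|.$\end{prop}

\begin{proof}The base change of $\pi$ to $V$ is the morphism
\begin{equation}\label{U_times_t}U\times\mt\to V,\qquad (g,\tau)\mapsto g\cdot F_{\tau}.\end{equation}
By \eqref{weights}, this is a homogeneous morphism of positively graded affine spaces of equal dimension. We will show that over any algebraically closed field $k$ the only point mapped to $F_0$ is $(1,0).$ Then \eqref{U_times_t} is finite by the graded Nakayama lemma. It is then flat, since both sides are regular schemes of the same dimension. Its degree is the product of the weights of $V$ divided by the product of the weights of $U\times\mt,$ which is $|W|.$

Suppose that $g\cdot F_{\tau}=F_0.$ Then the anticanonical model of $S_{\tau}$ is identified with
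$$Y:=\Proj k[x,y,z,\zeta]/(\widetilde{F_0}),$$
compatibly with the embeddings of $C.$ The group $k^{\times}$ acts on $Y$ by the weight grading. It preserves $C$ and scales the coordinate $u$ with weight $1.$ By fact 2), this action lifts to $S_{\tau}.$ The action on $\Pic S_{\tau}$ is through the finite group $W,$ and it is trivial because $k^{\times}$ is divisible. Therefore each element $\tau(l)\in\Pic^0C=k$ is invariant under scaling. So $\tau=0.$

The value of $F_{\tau}$ at $\tau=0$ is the polynomial $F_0,$ since all $a_{\mu}$ have positive weight. Hence $g$ lies in the stabilizer $\Sigma\subset U(k)$ of $F_0.$ The group $\Sigma$ acts faithfully on $Y,$ hence on $S_0,$ and it fixes $C$ pointwise. An element of $\Sigma$ which acts trivially on $\Pic S_0$ descends to a projective transformation of the plane. This transformation fixes a cubic pointwise, so it is the identity. Thus $\Sigma$ embeds into $W.$ But $\Sigma$ is stable under the action of $k^{\times}$ on $U(k),$ which has positive weights. A finite group with this property is trivial, and so $g=1.$\end{proof}

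\begin{prop}\label{prop:singularity_side}For any commutative ring $K$ there is an isomorphism of bigraded rings
$$H^{\bullet}(U_K,K[V])\cong H^{\bullet}(\Gamma^{\bullet}\otimes K).$$\end{prop}

\begin{proof}Let $Z_n=\mt\times_{\cD}\dots\times_{\cD}\mt,$ with $n+1$ factors, be the \v Cech nerve of $\pi.$ By Proposition \ref{prop:finite_flat}, we have $Z_n=\Spec D^n,$ where $D^n$ is a graded projective $A$-module of rank $|W|^n.$ Such a module is free. By flat descent,
$$H^{\bullet}(U_K,K[V])=H^{\bullet}(\cD_K,\cO)=H^{\bullet}(D^{\bullet}\otimes K).$$
We now construct $\varphi:D^{\bullet}\to\cC^{\bullet}$ and check the remaining conditions (ii) and (iii) of Lemma \ref{lem:recognition}.

Proposition \ref{prop:finite_flat} implies that the stabilizers of $U$ on $V$ are finite. In characteristic zero they are therefore trivial, because $U$ is unipotent. So $Z_{n,\Q}\to\mt_{\Q}^{n+1}$ is a finite monomorphism, that is, a closed embedding. This is condition (ii).

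By Lemma \ref{lem:invariance}, for $w_0,\dots,w_n\in W$ the morphism
$$\mt_{\Q}\to\mt_{\Q}^{n+1},\qquad\tau\mapsto(\tau\circ w_0,\dots,\tau\circ w_n),$$
factors through $Z_{n,\Q}.$ The resulting homomorphism $D^n\to A\otimes\Q$ takes values in $A,$ since $D^n$ is finite over $A$ and $A$ is normal. These homomorphisms define $\varphi.$ The compatibility with the action of $W$ and with the cosimplicial structure can be checked on the subrings $v_i(A),$ where it holds by definition.

The homomorphism $\varphi$ gives $|W|^n$ points with values in $k_p$ in the fiber of $Z_n$ over the generic point $\xi\in\mt(k_p).$ Condition (iii) says that these points are distinct. It suffices to check this for $n=1.$ A point of $Z_1$ is a triple $(\tau_0,\tau_1,g)$ with $g\cdot F_{\tau_0}=F_{\tau_1},$ and our points have the form $(\xi,\xi\circ w,g_w(\xi)).$

For odd $p$ the group $W$ acts faithfully on $\mt_{\F_p}$ by Minkowski's lemma, so these points are distinct. For $p=2$ the kernel of this action is a normal $2$-subgroup of $W.$ Such a subgroup is trivial for $E_6,$ and it is contained in $\{\pm 1\}$ for $E_7$ and $E_8.$ By the cocycle identity for the elements $g_w,$ it remains to prove that $g_{-1}\not\equiv 1$ modulo $2$ in the last two cases.

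In these cases $F_{\tau}=y^2+\ell_{\tau}(x,z)y+F_{\tau}(x,0,z),$ where $\deg\ell_{\tau}<\deg y.$ The weight of $y$ is odd, while $h$ and the weights of $x,z$ are even. Hence
$$F_{-\tau}(x,y,z)=F_{\tau}(x,-y,z)=F_{\tau}(x,y-\ell_{\tau},z).$$
The stabilizers are trivial in characteristic zero, so up to inversion $g_{-1}$ is the substitution $y\mapsto y-\ell_{\tau}.$ In characteristic $2,$ the polynomials without terms linear in $y$ form a proper closed $U$-stable subset of $V.$ Since \eqref{U_times_t} is surjective, $\ell_{\tau}$ is not identically zero modulo $2.$ This gives (iii), and Lemma \ref{lem:recognition} completes the proof.\end{proof}

\section{Cohomology of translations}
\label{sec:translations}

In this section $p$ is a fixed prime, and the coordinate $t$ on $\Ga$ has a fixed weight $\omega>0.$

\subsection{Symmetric powers over the Frobenius kernel}
\label{ssec:alpha_p}

Let $\alpha_p$ be the Frobenius kernel of $\Ga$ over $\F_p.$ Its representations are the modules over $\F_p[\partial]/(\partial^p),$ where $\partial$ lowers the weight by $\omega.$ Below, ``free'' refers to this algebra. The tensor product of a free module with any module is free. The group $H^s(\alpha_p,\F_p)$ is one-dimensional of weight $\omega\nu_s,$ where $\nu_s$ is given by \eqref{nu}.

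The next lemma is a known analogue of the results of Almkvist and Fossum \cite{AF} on the cyclic group of order $p.$ We include its short proof.

\begin{lemma}\label{lem:symmetric_powers}Let $L$ be a free module of rank one with generator $v.$ Then $\Sym(L)$ is the direct sum of the trivial module $\F_p[v^p]$ and a free module.\end{lemma}

\begin{proof}If $p\nmid n,$ then $\Sym^nL$ is a direct summand of $L\otimes\Sym^{n-1}L,$ hence it is free. Let $n>0$ be divisible by $p.$ In the exact Koszul complex
$$0\to\Lambda^pL\otimes\Sym^{n-p}L\to\dots\to L\otimes\Sym^{n-1}L\to\Sym^nL\to 0$$
all terms except the two outer ones are free. So $H^s(\alpha_p,\Sym^nL)\cong H^{s+p-1}(\alpha_p,\Sym^{n-p}L)$ for $s>0,$ up to a shift of weight. By induction this space is one-dimensional.

The element $v^n$ is invariant. It spans a direct summand, with the projection induced by $L\to L/\partial L.$ The complementary summand has no higher cohomology, and so it is free.\end{proof}

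\subsection{Tuples of polynomials}
\label{ssec:tuples}

We work over $\Z_{(p)}.$ Let $X$ be the affine space of monic polynomials
$$g(x)=x^p+b_1x^{p-1}+\dots+b_p,$$
and let $P_n$ be the affine space of polynomials of degree less than $n.$ Fix $l\geq 0$ and a subset $J\subset\{1,\dots,l\}.$ We put
$$E_J:=X\times\prod_{i=1}^lP_{n_i},\qquad n_i=\begin{cases}p-1 & \text{for }i\in J;\\ p & \text{for }i\notin J.\end{cases}$$
The points of $E_J$ are written as $(g,h_1,\dots,h_l).$ The group $\Ga$ acts by the simultaneous translation $x\mapsto x+t.$ We give $b_i$ the weight $i\omega.$ We also fix integers $\omega_1,\dots,\omega_l,$ and give the coefficient of $x^a$ in $h_i$ the weight $\omega_i-a\omega.$

Besides the weight, the ring $\cO(E_J)$ is graded by the degrees in the coefficients of each $h_i.$ We refer to the weight together with these $l$ degrees as the multidegree. In each multidegree, the terms of the cobar complex of $\Ga$ with coefficients in $\cO(E_J)$ have finite rank.

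The algebra $\cO(E_J)[x]/(g)$ is free of rank $p$ over $\cO(E_J).$ Taking norms, we get the invariant functions
$$\Delta:=\operatorname{Norm}(g'(x)),\qquad N_i:=\operatorname{Norm}(h_i(x)),$$
of weights $p(p-1)\omega$ and $p\omega_i.$ We denote by $\Pi$ the polynomial algebra $\F_p[\Delta,N_1,\dots,N_l].$

\begin{theo}\label{th:translations}For $s>0,$ the group $H^s(\Ga,\cO(E_J))$ is annihilated by $p,$ and it is a free $\Pi$-module. It has a basis indexed by the subsets $J'\subset J.$ The basis element corresponding to $J'$ has weight
$$\omega\nu_{s+|J'|}+\sum_{i\in J'}\big(\omega_i-(p-1)\omega\big).$$
Its degree in $h_i$ is $1$ for $i\in J',$ and $0$ otherwise.\end{theo}

\begin{proof}The spectrum of $\cO(E_J)[x]/(g)$ parametrizes the points of $E_J$ together with a root of $g.$ Translating this root to zero, we identify it equivariantly with the product of $\Ga$ and an affine scheme with trivial action. So this algebra has no higher cohomology. Multiplication by $p$ on $\cO(E_J)$ factors through it, by means of the trace. This gives the first assertion.

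We now treat the case $J=\emptyset.$ Put $E=E_{\emptyset}$ and $H^s=H^s(\Ga,\cO(E)).$ Let $\alpha\in H^1$ and $\beta\in H^2$ be the classes of the cocycles
$$t\qquad\text{and}\qquad \frac{(t_1+t_2)^p-t_1^p-t_2^p}{p}.$$
Put $\gamma_{2r}=\beta^r$ and $\gamma_{2r+1}=\alpha\beta^r,$ so that $\gamma_s$ has weight $\omega\nu_s.$

\smallskip
{\noindent\bf Claim 1.} {\it For $s>0,$ multiplication by $\gamma_s$ is an injective map $\Pi\to H^s.$}
\smallskip

Take the field $k=\F_p(a,c_1,\dots,c_l)$ and the point of $E(k)$ given by $g=x^p-a^{p-1}x$ and the constant polynomials $h_i=c_i.$ It is fixed by the subgroup $\F_p\cdot a\cong\Z/p$ of $\Ga(k).$ We obtain a ring homomorphism $H^{\bullet}\to H^{\bullet}(\Z/p,k).$ The class $\alpha$ goes to a nonzero homomorphism $\Z/p\to k.$ The class $\beta$ goes to a nonzero multiple of the class of the extension $\Z/p^2,$ because its cocycle describes the addition of Witt vectors of length two. Hence all $\gamma_s$ have nonzero images. The images of $\Delta$ and $N_i$ are $(-a^{p-1})^p$ and $c_i^p,$ and these are algebraically independent over $\F_p.$ Claim 1 follows.

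\smallskip
{\noindent\bf Claim 2.} {\it For $s>0$ and in each multidegree, the dimension of $H^s(\Ga,\cO(E)/p)$ is at most that of $\Pi\gamma_s\oplus\Pi\gamma_{s+1}.$}
\smallskip

Modulo $p,$ the span $M$ of $b_1,\dots,b_{p-1}$ is a $\Ga$-submodule of $\cO(E)/p.$ Filter this ring by the powers of the ideal generated by $M.$ In each multidegree the induced filtration of the cobar complex is finite. The associated graded module is
$$\F_p[b_p]\otimes\Sym(M)\otimes\bigotimes_{i=1}^l\Sym(L_i),$$
where $L_i$ is the span of the coefficients of $h_i,$ and $\Ga$ acts on the first factor by $b_p\mapsto b_p+t^p.$ The first factor is the ring of functions on $\Ga/\alpha_p.$ By Shapiro's lemma, the cohomology of the associated graded module is
\begin{equation}\label{E_1}H^{\bullet}\Big(\alpha_p,\ \Sym(M)\otimes\bigotimes_{i=1}^l\Sym(L_i)\Big).\end{equation}

Each $L_i$ is free of rank one, generated by the constant term $h_i(0).$ The module $M$ is a Jordan block of size $p-1,$ generated by $b_{p-1}.$ Hence $\Sym(M)=\Sym(L)/(\eta),$ where $L$ is free on a generator $v$ of weight $(p-1)\omega,$ and $\eta=\partial^{p-1}v$ has weight zero. By Lemma \ref{lem:symmetric_powers}, the higher cohomology of $\Sym(L)$ lies in polynomial degrees divisible by $p.$ So $\eta$ acts on it by zero, and for $s>0$ we get exact sequences
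$$0\to H^s(\alpha_p,\F_p)[v^p]\to H^s(\alpha_p,\Sym(M))\to H^{s+1}(\alpha_p,\F_p)[v^p]\to 0.$$
Applying Lemma \ref{lem:symmetric_powers} to each $L_i$ as well, we see that the part of \eqref{E_1} in degree $s>0$ is isomorphic, as a multigraded vector space, to
$$\big(H^s(\alpha_p,\F_p)\oplus H^{s+1}(\alpha_p,\F_p)\big)\otimes\F_p[v^p,h_1(0)^p,\dots,h_l(0)^p].$$
The elements $v^p$ and $h_i(0)^p$ have the same multidegrees as $\Delta$ and $N_i.$ Claim 2 follows.

\smallskip
Since $p$ annihilates $H^s$ for $s>0,$ we have exact sequences
$$0\to H^s\to H^s(\Ga,\cO(E)/p)\to H^{s+1}\to 0,\qquad s>0.$$
Comparing the dimensions given by the two claims, we conclude that $H^s=\Pi\gamma_s.$ This settles the case $J=\emptyset.$

For general $J$ we use induction. Suppose that the theorem holds for $J,$ and take $i\notin J.$ Then $\cO(E_{J\cup\{i\}})=\cO(E_J)/(\eta_i),$ where $\eta_i$ is the coefficient of $x^{p-1}$ in $h_i.$ The function $\eta_i$ is invariant, it has weight $\omega_i-(p-1)\omega,$ and it has degree $1$ in $h_i.$ The higher cohomology of $\cO(E_J)$ lies in degrees in $h_i$ divisible by $p,$ so $\eta_i$ acts on it by zero. For $s>0$ we obtain exact sequences of $\Pi$-modules
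$$0\to H^s(\Ga,\cO(E_J))\to H^s(\Ga,\cO(E_{J\cup\{i\}}))\to H^{s+1}(\Ga,\eta_i\cO(E_J))\to 0.$$
The outer terms are free, and their bases together have the required multidegrees.\end{proof}

\section{Hodge cohomology of classifying stacks}
\label{sec:main}

\subsection{The comparison theorem}
\label{ssec:comparison}

Recall that for $G=PGL_n$ the space $V$ consists of the polynomials $x^n+c_1x^{n-1}+\dots+c_n,$ and $U=\Ga$ acts by $x\mapsto x+t.$ Here $c_i$ has weight $i$ and $t$ has weight $1.$

\begin{theo}\label{th:comparison}Let $G$ be one of $PGL_n,$ $E_6,$ $E_7,$ $E_8,$ and let $K$ be a commutative ring. There is an isomorphism of rings $H^{\bullet}(G_K,K[\mg])\cong H^{\bullet}(U_K,K[V]),$ which identifies $H^{s+j}(BG_K,\Omega^j)$ with the part of weight $j$ in $H^s(U_K,K[V]).$\end{theo}

\begin{proof}For groups of type $E$ we combine Propositions \ref{prop:group_side} and \ref{prop:singularity_side}.

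Let $G=PGL_n,$ and let $L$ be the standard representation of $GL_n.$ By the Cauchy formula \cite{ABW}, the module $\Sym^j(\gl_n^*)$ has a filtration with subquotients $S_{\lambda}(L)\otimes S_{\lambda}(L^*).$ Here $S_{\lambda}$ is the Schur functor, and $\lambda$ runs over the partitions of $j$ with at most $n$ parts. The cohomology of such a subquotient is the $\Ext$ from a Weyl module to a Schur module, and it vanishes in positive degrees \cite[II.4.13, II.B.4]{J}. Further, $\Z[\gl_n]^{GL_n}$ is the polynomial ring on the coefficients of the characteristic polynomial. The center of $GL_n$ is a torus and acts trivially. So by base change we get
$$\bR\Gamma(PGL_n,K[\gl_n])=K[V].$$

The group $\Ga$ acts on $\gl_n$ by subtracting scalar matrices. This action commutes with $PGL_n,$ and it induces the translation action on $V.$ The projection $\gl_n\to\pgl_n$ is a trivial $\Ga$-torsor, so that
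$$\bR\Gamma(\Ga,K[\gl_n])=K[\pgl_n].$$
By the two Hochschild--Serre spectral sequences, the inflation maps
$$H^{\bullet}(PGL_n,K[\pgl_n])\to H^{\bullet}(PGL_n\times\Ga,K[\gl_n])\leftarrow H^{\bullet}(\Ga,K[V])$$
are isomorphisms. Both are ring homomorphisms, and both preserve the weight.\end{proof}

\subsection{Computation of the torsion}
\label{ssec:torsion}

We now bring the pairs $(V,U)$ to the form considered in Subsection \ref{ssec:tuples}.

\begin{lemma}\label{lem:normal_forms}For the pairs $(G,p)$ in the table below, where $p\nmid m,$ there is an isomorphism of stacks $[V/U]\cong[E_J/\Ga]$ over $\Z_{(p)},$ compatible with the weights. The parameters of $E_J$ are as follows.
$$\begin{array}{c|c|c|c}
(G,p) & \omega & \omega_i,\ i\notin J & \omega_i,\ i\in J\\ \hline
(PGL_{pm},p) & 1 & 2p,\ 3p,\ \dots,\ mp & -\\
(E_6,2) & 3 & 8,\ 12 & 2\\
(E_6,3) & 4 & - & 6,\ 9\\
(E_7,3) & 4 & 18 & 6\\
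(E_8,5) & 6 & - & 20
\end{array}$$\end{lemma}

\begin{proof}For $PGL_{pm}$ we use approximate roots of polynomials \cite{AM}. Let $F$ be monic of degree $pm.$ Since $m$ is invertible, there is a unique monic polynomial $g$ of degree $p$ with $\deg(F-g^m)<p(m-1).$ Indeed, the equations for $b_1,\dots,b_p$ form a triangular system with $m$ on the diagonal. Division with remainder gives a unique expansion
$$F=g^m+h_1g^{m-2}+h_2g^{m-3}+\dots+h_{m-1},\qquad \deg h_i<p.$$
This defines an isomorphism $V\cong X\times P_p^{m-1}.$ It commutes with translations, and $\omega_i=(i+1)p.$

In each of the other cases we choose one of the variables $x,y,z.$ Let $\Ga\subset U$ be the group of its translations, and let $U'\subset U$ be the subgroup fixing this variable. Then $U=U'\rtimes\Ga.$ We will exhibit a $\Ga$-stable subspace $V'\subset V$ such that the action map $U'\times V'\to V$ is an isomorphism. This gives $[V/U]\cong[V'/\Ga].$ In all the formulas $g$ is monic of degree $p.$

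For $(E_6,2)$ we choose $y.$ Unique translations of $z$ and $x$ remove the terms $y^2$ and $x^2,$ since $3$ is invertible. The remaining polynomials are
$$z^2-x^3+z\,g(y)+x\,h_1(y)+h_2(y)+xz\,h_3,\qquad h_1,h_2\in P_2,\quad h_3\in P_1.$$

For $(E_6,3)$ we choose $x.$ Unique translations of $z$ and $y$ remove the terms $y^2$ and $yz,$ since $2$ is invertible. We are left with
$$y^2z+z^2-g(x)+z\,h_1(x)+y\,h_2(x),\qquad h_1,h_2\in P_2.$$

For $(E_7,3)$ we choose $x.$ We complete the square in $y,$ and then we remove the term $x^3$ by a translation of $z.$ This gives
$$y^2+z^3-z\,g(x)+h_1(x)+z^2h_2(x),\qquad h_1\in P_3,\quad h_2\in P_2.$$

For $(E_8,5)$ we choose $z.$ We complete the square in $y$ and then the cube in $x.$ This gives
$$y^2-x^3+g(z)+x\,h_1(z),\qquad h_1\in P_4.$$

In each case the substitution from $U'$ is unique and depends polynomially on the point of $V.$ The weights $\omega$ and $\omega_i$ are read from the table in Subsection \ref{ssec:equations}.\end{proof}

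\begin{theo}\label{th:torsion}Let $(G,p)$ be a pair from Lemma \ref{lem:normal_forms}. There are invariants $\Delta,N_1,\dots,N_l\in\Z_{(p)}[\mg]^G,$ of weights $p(p-1)\omega,p\omega_1,\dots,p\omega_l,$ such that for each $s>0$ the group $H^{s,\bullet}(G,\Z_{(p)})$ is a free module over $\F_p[\Delta,N_1,\dots,N_l].$ Its Hilbert series is
$$T_s(q)=\frac{\sum\limits_{J'\subset J}q^{\omega\nu_{s+|J'|}}\prod\limits_{i\in J'}q^{\omega_i-(p-1)\omega}}{(1-q^{p(p-1)\omega})\prod\limits_{i=1}^l(1-q^{p\omega_i})}.$$\end{theo}

\begin{proof}By Theorem \ref{th:comparison} and Lemma \ref{lem:normal_forms}, we have an isomorphism of bigraded rings $H^{\bullet,\bullet}(G,\Z_{(p)})\cong H^{\bullet}(\Ga,\cO(E_J)).$ So the assertion follows from Theorem \ref{th:translations}.\end{proof}

Substituting the parameters from Lemma \ref{lem:normal_forms}, we obtain the table of Theorem \ref{th:torsion_intro}.

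The groups $H^{s,j}(G,\Z)$ are finitely generated, for example by Theorem \ref{th:comparison}. For $s=0$ they are free, and their ranks are the coefficients of $\prod_i(1-q^{d_i})^{-1},$ where $d_i$ are the fundamental degrees of $W.$ For $s>0$ they are finite, and by Theorem \ref{th:totaro} their orders are divisible only by torsion primes. Thus Theorem \ref{th:torsion} gives all the integral groups listed after Theorem \ref{th:torsion_intro}. Over a field we get the following statement.

\begin{cor}\label{cor:fields}Let $(G,p)$ be as in Theorem \ref{th:torsion}, and let $k$ be a field of characteristic $p.$ Then
$$\sum_{j\geq 0}\dim H^{s+j}(BG_k,\Omega^j)\,q^j=\begin{cases}\prod_i(1-q^{d_i})^{-1}+T_1(q) & \text{for }s=0;\\ T_s(q)+T_{s+1}(q) & \text{for }s>0.\end{cases}$$\end{cor}

\begin{proof}We may assume that $k=\F_p.$ It then suffices to apply the exact sequences
$$0\to H^{s,j}(G,\Z_{(p)})/p\to H^{s,j}(G,\F_p)\to H^{s+1,j}(G,\Z_{(p)})[p]\to 0.$$\end{proof}

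\begin{example}In characteristic $5,$ the ring of invariant polynomials on the Lie algebra of $E_8$ has the Hilbert series
$$\prod_{i\in\{2,8,12,14,18,20,24,30\}}\frac{1}{1-q^i}\ +\ \frac{q^6+q^{26}}{(1-q^{100})(1-q^{120})}.$$
It is isomorphic to the ring of polynomial functions of a monic quintic and a polynomial of degree at most three which are invariant under simultaneous translation. The first invariant which does not lift to characteristic zero has weight $6.$ It is the coefficient of $z^4$ in the quintic.\end{example}

\end{document}
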